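# Global extremals of the conformally invariant Sobolev–curl inequality in high dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** In dimension $n=2k+1$ the curl $*d$ acts on $k$-forms, and the Sobolev–curl inequality modulo closed forms is conformally invariant at $p=2n/(n+1)$. Mederski conjectured that for $n=3$ its extremals are toroidal. We prove the corresponding statement for every sufficiently large odd $n$, with no symmetry assumption on the competitors. The sharp constant equals, up to an explicit factor, a scalar Sobolev constant of the hyperbolic space $\mathbb H^{k+1}$. The extremal is unique up to multiples, conformal maps and gauge. We also obtain a three-term expansion of the constant, quadratic stability, and a geometric rate for the inverse iteration. The dimension threshold is not explicit, and the proof does not cover $n=3$.

## 1. Introduction

The curl annihilates closed forms, so it can only control the distance of a form from the closed ones. Rearrangement does not apply to this distance, and the symmetry of extremals has to be proved by other means.

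Throughout the paper,
$$n=2k+1,\qquad m=k+1,\qquad p=\frac{2n}{n+1},\qquad q=\frac{2n}{n-1}.$$
For a $k$-form $\alpha\in L^q(\mathbb R^n)$ with $0\ne d\alpha\in L^p$ put
$$Q(\alpha)=\frac{\|d\alpha\|_p}{\inf_{dw=0}\|\alpha+w\|_q},\qquad S_n=\inf Q>0. \tag{1.1}$$
The quotient is conformally invariant. We call $\alpha$ *gauge-minimal* if the infimum in the denominator is attained at $w=0$. Equivalently, $*|\alpha|^{q-2}\alpha$ is closed.

Write the points of $\mathbb R^m\times\mathbb R^k$ as $(\rho\theta,y)$ with $\rho>0$ and $\theta\in\mathbb S^k$. The Euclidean metric is $\rho^2(g_{\mathbb H^m}+g_{\mathbb S^k})$, where $\mathbb H^m=\{(\rho,y)\}$ is the half-space model. The *toroidal* forms are
$$A(\psi)=\psi(\rho,y)\,\mathrm{vol}_{\mathbb S^k}.$$
They are gauge-minimal, so conformal invariance gives
$$S_n\le|\mathbb S^k|^{1/n}\Lambda_m,\qquad \Lambda_m=\inf_{0\ne\psi\in\mathcal D^{1,p}(\mathbb H^m)}\frac{\|\nabla\psi\|_p}{\|\psi\|_q}. \tag{1.2}$$

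Gauge-minimized Sobolev–curl inequalities were introduced by Mederski and Szulkin [MS]. For $n=3$, Frank and Loss [FL1, FL2] asked for the sharp constant in (1.1) and proved that it is attained. Wang and Zhang [WZ1] studied (1.1) for $n\equiv3\pmod4$ and showed that the Killing forms of Loss–Yau type are unstable; see also Bieganowski and Mederski [BM]. These forms are optimal in the sharp helicity inequality [WZ2], whose denominator is different.

Mederski [Me] found the reduction (1.2) for $n=3$ and classified the extremals within the toroidal class. He conjectured that they are the global extremals, and asked whether his inverse iteration converges geometrically. We settle the analogue of the conjecture in high dimensions, and prove a geometric rate there for the quotients of the iterates.

### 1.1. Main results

Following [Me], for gauge-minimal $\alpha$ let $I(\alpha)$ be the gauge-minimal form with $dI(\alpha)=*|\alpha|^{q-2}\alpha$.

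**Theorem 1.1.** *There is $n_0$ such that the following holds for every odd $n\ge n_0$.*

(a) (Sharp constant.) *$S_n=|\mathbb S^k|^{1/n}\Lambda_m$. As $n\to\infty$,*
$$S_n=|\mathbb S^n|^{1/n}\Big(\frac{n+1}2-\frac1{2(n+1)}-\frac1{6(n+1)^2}+o(n^{-2})\Big).$$

(b) (Classification.) *There is a positive, radially decreasing minimizer $\psi_*$ for $\Lambda_m$ such that the set $\mathcal M$ of extremals of (1.1) consists exactly of the forms*
$$c\,\Phi^*A(\psi_*)+w,$$
*where $c\ne0$, $\Phi$ is a Möbius transformation and $w\in L^q$ is closed.*

(c) (Stability.) *There is $c_n>0$ such that every admissible $\alpha$ satisfies*
$$\|d\alpha\|_p^2-S_n^2\inf_{dw=0}\|\alpha+w\|_q^2\ge c_n\inf_{\alpha'\in\mathcal M}\|d\alpha-d\alpha'\|_p^2 .$$

(d) (Rate of the inverse iteration.) *There are $\varepsilon_n>0$ and $\theta_n<1$ such that*
$$Q(I(\alpha))-S_n\le\theta_n\,(Q(\alpha)-S_n)$$
*for every gauge-minimal $\alpha$ with $Q(\alpha)\le S_n+\varepsilon_n$.*

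### 1.2. The three steps of the proof

On $\mathbb S^n$, an extremal and its dual form combine into one function $U$ with values in $\Lambda^m\mathbb R^{n+1}$. Killing forms correspond to constant functions.

First, a weighted Bochner formula shows that a power of $|U|$ nearly optimizes the scalar Sobolev inequality. The dimensionally sharp stability theorem of Dolbeault, Esteban, Figalli, Frank and Loss [DEFFL] then forces $U$ to be close to a constant $\omega$. Pairing a Bochner formula with the scalar inequality goes back to Hijazi [Hi]. Seo [Seo] uses it, together with a divergence identity like (3.2), for a coupled Dirac system.

Second, we show that $\omega$ is almost decomposable. Most constants have no continuous symmetry, and the relevant energy differences have relative size $n^{-3}$. We detect them with the one-particle density matrix of $\omega$, a standard tool for fermions [Co].

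Third, we bound the number of nonpositive directions of the second variation. The bound leaves so little room for the conformal orbit of $U$ that $U$ must be invariant under $SO(m)\times SO(m)$.

### 1.3. Notation and organization

Put $N=n+1=2m$, $\kappa=1/k=q-2$ and $2^*=2n/(n-2)$. From now on integrals are taken over $\mathbb S^n$ with respect to the uniform probability measure. We write $\langle\cdot,\cdot\rangle$ for the pointwise inner product and $(\cdot,\cdot)$ for its integral. A point is removable for the forms in (1.1), so stereographic projection turns $S_n$ into
$$S=|\mathbb S^n|^{-1/n}S_n .$$

Unless a proof begins by fixing $n$, constants $C$ are independent of $n$. The symbol $o(\cdot)$ refers to $n\to\infty$ and is uniform in the extremal. We always assume that $n$ is large.

Section 2 sets up the problem. Sections 3–5 carry out the three steps, and Section 6 proves Theorem 1.1.

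## 2. Variational framework

### 2.1. Pairs of forms

A *pair* $U=(\alpha,\beta)$ consists of a $k$-form and an $m$-form on $\mathbb S^n$. We identify it with the function $x\wedge\alpha+\beta$, which takes values in $\Lambda^m\mathbb R^N$. Define
$$DU=(d^*\beta,d\alpha),\qquad D'U=(d^*\alpha,d\beta),\qquad \Gamma U=(\alpha,-\beta),\qquad K=D-m,$$
$$a=\sqrt2\,|\alpha|,\qquad b=\sqrt2\,|\beta|,\qquad r=|U|,\qquad [U]_s^s=\tfrac12\int(a^s+b^s).$$
Then $\Gamma D=-D\Gamma$, and $|[D,u]U|\le|\nabla u||U|$ for scalar functions $u$.

The covariant derivative has the orthogonal decomposition [Sem]
$$\begin{aligned}\nabla_v\alpha&=T_v\alpha+\tfrac1m\iota_vd\alpha-\tfrac1{m+1}v\wedge d^*\alpha,\\ \nabla_v\beta&=T_v\beta+\tfrac1{m+1}\iota_vd\beta-\tfrac1mv\wedge d^*\beta,\end{aligned}\tag{2.1}$$
where $T$ is the twistor operator. Thus $|\nabla U|^2=|TU|^2+\frac1m|DU|^2+\frac1{m+1}|D'U|^2$. The Bochner formula reads
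$$(\nabla U,\nabla\tilde U)+km(U,\tilde U)=(DU,D\tilde U)+(D'U,D'\tilde U),\qquad U,\tilde U\in H^1. \tag{2.2}$$

The componentwise derivative of the function $U$ is
$$\partial_vU=x\wedge(\nabla_v\alpha-\iota_v\beta)+\nabla_v\beta+v\wedge\alpha .$$
Hence constants satisfy $KU=0$, and $|\partial U|^2=|\nabla U|^2-2\langle DU,U\rangle+m|U|^2$. By (2.2), the componentwise Laplacian is
$$-\Delta=K^2+2kK+D'^*D'. \tag{2.3}$$
It commutes with $D$, because $D'D=0$.

Let $E^+,E^0,E^-$ be the positive, zero and negative spectral subspaces of $D$. Then $E^+\oplus E^-=\ker D'$. Since $-\Delta=j(j+2k)$ on spherical harmonics of degree $j$, formula (2.3) shows that $K=j$ on the degree $j$ part of $E^+$. Applying $\Gamma$ gives $D\le-m$ on $E^-$.

We write $P_0$ for the mean value, $P_1$ for the projection onto the mean-zero part of $E^+$, and $P_-$ for the projection onto $E^0\oplus E^-$. For any function $\xi$ with harmonic components $\xi_j$ put $\|\xi\|_*^2=\sum_j j\|\xi_j\|_2^2$. On $E^+$ this equals $(K\xi,\xi)$.

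### 2.2. Scalar inequalities

We use three known results. The first two extend to vector-valued functions by Minkowski's inequality.

* The sharp Sobolev inequality of order $1/2$ [Lie, Be2]:
$$\|\xi\|_q^2\le\|\xi\|_2^2+\kappa\|\xi\|_*^2. \tag{2.4}$$
* Hypercontractivity [Be1]: a polynomial of degree at most $j$ satisfies $\|\xi\|_t\le(t-1)^{j/2}\|\xi\|_2$ for $t\ge2$. We use this without further comment.
* Stability [DEFFL, Theorem 1.1]: let $\mathcal Y(f)=\frac4{n(n-2)}\|\nabla f\|_2^2+\|f\|_2^2$. There is an absolute constant $c>0$ such that
$$\mathcal Y(f)-\|f\|_{2^*}^2\ge\frac cn\inf_{f_0}\mathcal Y(f-f_0), \tag{2.5}$$
where $f_0$ runs over the conformal images of constants.

Put $L(y)=k((1+y)^\kappa-1)$ for $y\ge0$. Then $\log(1+y)\le L(y)\le y$.

**Lemma 2.1.** *If $y\ge0$ and $\|y\|_t=o(1)$ for every fixed $t$, then*
$$\int L(y)|\xi|^2\le o(1)\big(\|\xi\|_2^2+\|\xi\|_*^2\big).$$

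*Proof.* Fix $s\ge1$. Bernoulli's inequality gives $1+s\kappa L(y)\le(1+y)^{s\kappa}$, and the right side has $L^n$ norm $1+o(\kappa)$. Hölder's inequality and (2.4) yield $s\int L(y)|\xi|^2\le o(1)\|\xi\|_2^2+2\|\xi\|_*^2$. Since $s$ is arbitrary, the claim follows. ∎

### 2.3. The dual problem

Let $\mathcal X=\{F\in L^p:D'F=0\}$. Extend $D^{-1}$ by zero on $\ker D$. By Hodge theory [Sc] it maps $L^p$ boundedly into $W^{1,p}\subset L^q$.

Every $F=(F_1,F_2)\in\mathcal X$ has the form $(d^*\beta,d\alpha)$, and then $(F,D^{-1}F)=2(F_1,\alpha)$. By the Hahn–Banach theorem, the maximum of $(F_1,\alpha)/\|F_1\|_p$ over coexact $F_1$ is the denominator of $Q(\alpha)$. Also $[F]_p^2\ge2\|F_1\|_p\|F_2\|_p$, with equality when the two norms agree. Therefore
$$S^{-1}=\sup\{(F,D^{-1}F):F\in\mathcal X,\ [F]_p=1\}. \tag{2.6}$$
Each admissible $\alpha$ has an *associated pair* $F$: its components have norm $2^{-1/2}$, $F_2$ is a positive multiple of $d\alpha$, and $(F,D^{-1}F)=1/Q(\alpha)$.

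Testing (2.6) with a constant gives $S\le m$. By (2.4), $k\|\xi\|_q^2\le(D\xi,\xi)$ on $E^+$, whence $(F,D^{-1}F)\le\kappa\|F\|_p^2\le2\kappa[F]_p^2$. So
$$k/2\le S\le m .$$

Orientation-preserving conformal maps act on $F$ by pulling back $*F_1$ and $F_2$. They act on $U$ by pulling back $\alpha$ and $*\beta$. The operator $D$ intertwines these actions.

**Lemma 2.2.** *After conformal transformations, every maximizing sequence for (2.6) has a subsequence converging in $L^p$.*

*Proof.* Fix $n$. Let $\mu_j$ be the probability measure whose density is the integrand of $[F_j]_p^p$. By Hersch's lemma [He] we may assume that its barycentre is $0$. Pass to weak limits $F_j\rightharpoonup F$ and $\mu_j\rightharpoonup\mu$.

The pairs $\xi_j=D^{-1}(F_j-F)$ tend weakly to zero in $W^{1,p}$. By Lions' lemma [Lio], $|\xi_j|^q$ tends along a subsequence to an atomic measure. By Hölder's inequality, so does $\langle F_j-F,\xi_j\rangle$; call its limit $\sum c_i\delta_{x_i}$.

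For a cutoff $\chi$ we have $D(\chi\xi_j)=\chi(F_j-F)+o(1)$ in $L^p$. Applying (2.6) to this pair and shrinking the support of $\chi$ gives $Sc_i\le\mu(\{x_i\})^{2/p}$. Thus
$$1\le[F]_p^2+\sum_i\mu(\{x_i\})^{2/p},\qquad [F]_p^p+\sum_i\mu(\{x_i\})\le1 .$$
Since $p<2$ and $\mu$ is not a Dirac mass, $[F]_p=1$. Uniform convexity gives strong convergence. ∎

Write a maximizer as $F=(a^\kappa\alpha,b^\kappa\beta)$ with $U=(\alpha,\beta)$. The Euler–Lagrange equation is
$$DU=SF,\qquad [U]_q=1. \tag{2.7}$$
We call $U$ a *ground state*. Up to multiples and gauge, the extremals of (1.1) are the first components of ground states.

## 3. Ground states are almost constant

**Lemma 3.1.** *Every ground state belongs to $H^1\cap L^\infty$.*

*Proof.* Fix $n$ and put $W=(a^{\kappa/2}\alpha,b^{\kappa/2}\beta)$. Let $\tau=\Phi^*-1$, where $\Phi$ is a rotation at distance $h$ from the identity. The standard inequalities for power maps give
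$$|\tau W|^2\le C\langle\tau F,\tau U\rangle,\qquad |\tau F|\le Cu|\tau W|,\qquad u=(r+r\circ\Phi)^{\kappa/2}.$$
The functions $u^{2n}$ are equi-integrable. Put $\xi=\tau D^{-1}F$. By (2.7), $(\tau F,\tau U)=S(\tau F,\xi)$, and hence
$$\|\tau W\|_2\le C\|u\xi\|_2\le\varepsilon\|\xi\|_q+C_\varepsilon\|\xi\|_p .$$
Here $\|\xi\|_q\le C\|\tau F\|_p\le C\|\tau W\|_2$ and $\|\xi\|_p\le Ch$. Thus $W\in H^1$, and the Sobolev embedding gives $F\in L^2$.

If $\phi$ is bounded, Lipschitz, zero near $0$ and eventually constant, then $\phi(a)\alpha\in H^1$. So $\nabla\alpha$ is defined almost everywhere on $\{a>0\}$, and the equations hold there pointwise. In particular $D'F=0$ gives
$$d^*\alpha=\kappa a^{-1}\iota_{\nabla a}\alpha,\qquad d\beta=-\kappa b^{-1}db\wedge\beta. \tag{3.1}$$

Let $\phi$ also be nondecreasing. Apply (2.2) to $\phi(a)\alpha$ and $\tilde\phi(a)\alpha$, where $\tilde\phi$ is a cutoff of the same kind that equals $1$ on the support of $\phi$. The term $-\phi'\langle\iota_{\nabla a}\alpha,d^*\alpha\rangle$ on the right is nonpositive by (3.1). Young's inequality then gives
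$$(1-\kappa^2)\int\phi(a)|\nabla\alpha|^2\le\int\big(\phi(a)+a\phi'(a)\big)|d\alpha|^2 .$$
The same holds for $*\beta$. Letting $\phi\to1$ with $a\phi'$ bounded shows that $U\in H^1$. Truncated powers give
$$\|\nabla a^t\|_2^2+\|\nabla b^t\|_2^2\le Ct^3\int r^{2t+2\kappa},\qquad t\ge1.$$
Since $2+2\kappa<2^*$, Moser iteration shows that $U$ is bounded. ∎

Define a vector field $J$ by $J\cdot v=\langle v\wedge\alpha,\beta\rangle$, so that $|J|\le|\alpha||\beta|$. For a scalar function $u$, testing (2.7) with $u\Gamma U$ gives
$$\frac S2\int u\,(a^q-b^q)=\int J\cdot\nabla u. \tag{3.2}$$

**Lemma 3.2 (Weighted Bochner inequality).** *Let $\phi=\phi(r)$ be positive and locally Lipschitz on $[0,\infty)$. Suppose that $|r\phi'|\le\theta\phi$, where $\kappa\le\theta\le\theta_0$. Then*
$$\int\big((1+\kappa-C\theta\kappa)\phi+r\phi'\big)|\nabla r|^2+km\int\phi r^2\le\Big(\frac kmS^2+C\Big)\int\phi\,r^{2+2\kappa} \tag{3.3}$$
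*for large $n$, with $C$ depending only on $\theta_0$.*

*Proof.* Write $|\alpha|=r\cos\vartheta$ and $|\beta|=r\sin\vartheta$. Put $Z=\cos2\vartheta$ and $g^2=|\nabla r|^2+r^2|\nabla\vartheta|^2$. Then $a^2=r^2(1+Z)$ and $b^2=r^2(1-Z)$. From (2.7) and (3.1),
$$|DU|^2\le S^2r^{2+2\kappa}(1+C\kappa Z^2),\quad S|a^\kappa-b^\kappa||J|\le Cr^{2+\kappa}|Z|,\quad |D'U|\le\kappa g. \tag{3.4}$$

*Step 1: a refined Kato inequality* (compare [CGH]). Let $\hat\alpha=\alpha/|\alpha|$ and let $v$ be a unit vector. The twistor component of $v\otimes\hat\alpha$ has squared length
$$1-\tfrac1m|v\wedge\hat\alpha|^2-\tfrac1{m+1}|\iota_v\hat\alpha|^2\le\tfrac m{m+1}.$$
The same bound holds for $\hat\beta$. By (2.1) and (3.1), the vector
$$\Big(\nabla|\alpha|-\frac{Sb^\kappa J}{m|\alpha|},\ \ \nabla|\beta|+\frac{Sa^\kappa J}{m|\beta|}\Big)$$
has length at most $\sqrt{m/(m+1)}\,|TU|+\kappa^2g$. Rotate its two entries by the angle $\vartheta$. By (3.4) they become $\nabla r+O(\kappa r^{1+\kappa})$ and $r\nabla\vartheta+O(r^{1+\kappa})$. Squaring gives
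$$|TU|^2\ge(1+\kappa-C\kappa^2)|\nabla r|^2+\tfrac14r^2|\nabla\vartheta|^2-Cr^{2+2\kappa}. \tag{3.5}$$

*Step 2: integration.* Apply (2.2) with $\tilde U=\phi U$. Since $\langle[D,\phi]U,DU\rangle=S(b^\kappa-a^\kappa)J\cdot\nabla\phi$, the bounds (3.4) give
$$\int\big(\phi|TU|^2+r\phi'|\nabla r|^2+km\,\phi r^2\big)\le\int\phi\Big[\Big(\frac kmS^2+CkZ^2\Big)r^{2+2\kappa}+C\theta\kappa g^2\Big].$$
To control the term with $Z^2$, take $u=\phi r^\kappa Z$ in (3.2). This is allowed because $uU$ is a locally Lipschitz function of $U$. We obtain
$$k\int\phi r^{2+2\kappa}Z^2\le C\int\phi r^{1+\kappa}\big(\theta|Z||\nabla r|+r|\nabla\vartheta|\big).$$
By Young's inequality and absorption, the left side is at most
$$\int\phi\big(C\theta\kappa|\nabla r|^2+\varepsilon r^2|\nabla\vartheta|^2+C_\varepsilon r^{2+2\kappa}\big).$$
Choose $\varepsilon$ small and insert (3.5). The terms with $\nabla\vartheta$ are absorbed, and (3.3) follows. ∎

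**Proposition 3.3.** *We have $S=m+O(1/N)$. After a conformal transformation, each ground state satisfies*
$$\int x\,r^{1-\kappa/2}=0,\qquad \|KU\|_2=o(1),\qquad \|U-\omega\|_t=o(1)\ \text{ for every fixed }t,$$
*where $\omega=P_0U/|P_0U|$.*

*Proof.* *Step 1: choice of the conformal map.* Put $f=r^{1-\kappa/2}$. It has the conformal weight of the scalar Sobolev inequality, and $\int f^{2^*}=\int r^q\le[U]_q^q=1$.

Use (3.3) with $\phi=\max(r,\varepsilon)^{-\kappa}$ and $\theta=\kappa$, and let $\varepsilon\to0$. Both $km(1-\kappa/2)^2$ and $n(n-2)/4$ equal $k^2+O(1)$. Therefore
$$\|f\|_{2^*}^2\le\mathcal Y(f)\le\Big(\frac{S^2}{m^2}+C\kappa^2\Big)\|f\|_{2^*}^{2^*}.$$
It follows that $S\ge m-C\kappa$, that $\|f\|_{2^*}\ge1-C\kappa$, and that the left side of (2.5) is $O(\kappa^2)$.

The infimum in (2.5) is thus $O(\kappa)$. Being smaller than $\mathcal Y(f)$, it is attained. We apply the conformal map that makes the minimizing $f_0$ constant. Minimality then gives $\int xf=0$, and $\|f-1\|_{2^*}=o(1)$. In particular,
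$$r\to1\ \text{in measure},\qquad \int_{\{r>2\}}r^q=o(1). \tag{3.6}$$

*Step 2: all moments are bounded.* Fix $t_2>2$; the constants in this step depend on $t_2$. For $1\le t\le t_2$ put
$$v=((r/2)^t-1)_+,\qquad M=\|v\|_2^2,\qquad M^*=\|v\|_{2^*}^2\ge M .$$
Use (3.3) with $\phi=\max(1,r/2)^{2t-2}$, and move the term $km\int\phi r^2$ to the right. By (3.6), the set $\{r\le2\}$ contributes at most $o(k)$ there. On $\{r>2\}$ we have $\phi r^2=4(1+v)^2$ and $k(r^{2\kappa}-1)\le4(1+v)$. Together with $M^*\le\mathcal Y(v)$, this gives
$$M^*\le M+c_t\int(r^{2\kappa}-1)v^2+C\kappa M+o(\kappa),\qquad c_t=\frac{(1+C\kappa)t^2}{2t-1}. \tag{3.7}$$

At $t_1=1+\sqrt\kappa$ we have $c_t=1+O(\kappa)$. Hölder's inequality yields
$$M^*\le(1+C\kappa)\Big(\int_{\{r>2\}}r^q\Big)^{2/n}M^*+o(\kappa).$$
By (3.6) the coefficient of $M^*$ on the right is eventually below $1-\kappa$. Hence $M=o(1)$ at $t=t_1$.

Now let $t_1\le t\le t_2$ and $s=n\kappa/(2t)\le1$. We have
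$$r^{2\kappa}v^2\le(1+C\kappa)v^{2+2\kappa/t}+C\kappa\mathbf 1_{\{r>2\}},$$
and Hölder's and Young's inequalities give
$$\int v^{2+2\kappa/t}\le M^{\kappa/t}\big(M+s(M^*-M)\big).$$
Moreover $(1+C\kappa)c_ts\le1$, because $t\ge t_1$. So whenever $M\le1$, inequality (3.7) implies
$$M(1-M^{\kappa/t})\le C\kappa M+o(\kappa).$$
For a small fixed $M_0>0$ and large $n$, this excludes $M=M_0$. As $M$ is continuous in $t$, we get $M<M_0$ at $t=t_2$. Thus every fixed moment of $r$ is bounded as $n\to\infty$.

*Step 3: closeness to a constant.* Equation (2.7) reads
$$KU=VU,\qquad V=\mathrm{diag}(Sa^\kappa-m,\ Sb^\kappa-m). \tag{3.8}$$
Since $a|Sa^\kappa-m|\le C(\kappa+|a-1|)(1+a)$, we have $\|KU\|_2\le C$. The function $g$ of Lemma 3.2 satisfies $g\le|\partial U|+r$. So (2.3) and (3.4) give $\|g\|_2\le C\sqrt k$.

Now (3.2) with $u=a-b$ shows that $\int|a-b|^{q+1}\le Ck^{-1/2}$. Hence $a,b\to1$ in every $L^t$, and $\|KU\|_2=o(1)$. The kernel of $K$ consists of the constants, and its other eigenvalues have modulus at least $1$. Therefore $\|U-P_0U\|_2=o(1)$. Interpolation with Step 2 completes the proof. ∎

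From now on ground states are normalized as in Proposition 3.3.

## 4. Selection of a decomposable form

### 4.1. Constant pairs

For $\omega,\eta\in\Lambda^m\mathbb R^N$ define a symmetric matrix $\gamma_{\omega\eta}$ by $x\cdot\gamma_{\omega\eta}x=\langle\iota_x\omega,\iota_x\eta\rangle$. Its trace is $m\langle\omega,\eta\rangle$. Hence
$$z_{\omega\eta}:=\langle\Gamma\omega,\eta\rangle=2x\cdot\gamma_{\omega\eta}x-\langle\omega,\eta\rangle$$
is a spherical harmonic of degree two. For unit $\eta$ write $\gamma_\eta=\gamma_{\eta\eta}$ and $z_\eta=z_{\eta\eta}$. Then $0\le\gamma_\eta\le1$, so $|z_\eta|\le1$ and $|\nabla z_\eta|\le2$. For unit $\omega$ and $\eta$,
$$\int z_\omega z_\eta=c_N\operatorname{tr}\big[(\gamma_\omega-\tfrac12)(\gamma_\eta-\tfrac12)\big],\qquad c_N=\frac8{N(N+2)} .$$

Fix a unit $\omega$. Choose an orthonormal eigenbasis $e_1,\dots,e_N$ of $\gamma_\omega$ with eigenvalues $\gamma_1\ge\dots\ge\gamma_N$. Put
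$$\omega_*=e_1\wedge\dots\wedge e_m,\qquad z=z_\omega,\qquad z_*=z_{\omega_*}=\sum_{i\le m}x_i^2-\sum_{j>m}x_j^2 .$$
The operator $\mathcal N=\sum_{j>m}e_j\wedge\iota_{e_j}$ counts the indices larger than $m$ in a basis form. Put $\nu(\eta)=\langle\mathcal N\eta,\eta\rangle$ and
$$\nu=\nu(\omega)=\sum_{j>m}\gamma_j=\sum_{i\le m}(1-\gamma_i).$$
Then $\sum_{i=1}^N\gamma_i(1-\gamma_i)\ge\gamma_m\nu+(1-\gamma_m)\nu=\nu$. Consequently, for unit $\eta$,
$$\int z^2\le\frac2{N+2}-c_N\nu,\quad \int z_*z_\eta=\frac2{N+2}-c_N\nu(\eta),\quad \|z_\eta-z_*\|_2^2\le2c_N\nu(\eta). \tag{4.1}$$

The distribution of $z_*$ has density proportional to $(1-z_*^2)^{m/2-1}$. Hence $H=z_*^2-\frac2{N+2}$ is a spherical harmonic of degree four, and
$$\int z_*^4=\frac{12+o(1)}{N^2},\qquad \|H\|_2^2=\frac{8+o(1)}{N^2}. \tag{4.2}$$

**Lemma 4.1.** *Let $\eta$ be a unit constant.*

(i) *$\|(P_0+P_1)(u\Gamma\eta)\|_2\le\|\nabla u\|_2/N$ for scalar functions $u$.*

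(ii) *$\|P_1(z_*\Gamma\eta)\|_2\le CN^{-3/2}\sqrt{1+\nu(\eta)}$.*

(iii) *$\|\langle\Gamma\eta,\xi\rangle\|_2\le CN^{-1/4}(\|\xi\|_2+\|\xi\|_*)$ for $\xi\in E^+$.*

(iv) *If $\eta$ is orthogonal to $\omega$ and to $\ker(\mathcal N-1)$, then $\|z_{\omega\eta}\|_2^2\le CN^{-2}\nu\,(1+\nu(\eta))$.*

*Proof.* (i) We have $(D+m)(u\Gamma\eta)=[D,u]\Gamma\eta$, and $D+m\ge N$ on $E^+$.

(ii) The pair $\Xi=(D+m)(z_*\Gamma\eta)$ satisfies $|\Xi|\le2$ and $(\Xi,\eta)=N\int z_*z_\eta$. By (4.1),
$$\|\Xi-2\eta\|_2^2\le8-4(\Xi,\eta)\le C(1+\nu(\eta))/N .$$
Apply $(D+m)^{-1}P_1$, which annihilates $\eta$.

(iii) The part of $\xi$ of degree larger than $\sqrt N$ has norm at most $N^{-1/4}\|\xi\|_*$. Let $\xi'$ be the remaining part and $u=\langle\Gamma\eta,\xi'\rangle$. This is a polynomial of degree at most $\sqrt N+2$, so $\|\nabla u\|_2\le CN^{3/4}\|u\|_2$. By (i), $\|u\|_2^2=(u\Gamma\eta,\xi')\le CN^{-1/4}\|u\|_2\|\xi\|_2$.

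(iv) Since $\eta\perp\omega$, we have $\|z_{\omega\eta}\|_2^2\le c_N\sum_{i,j}\langle\iota_i\omega,\iota_j\eta\rangle^2$. By the Cauchy–Schwarz inequality the block $i,j>m$ contributes at most $\nu\,\nu(\eta)$ to the sum. So does the block $i,j\le m$, whose entries are $-\langle e_j\wedge\omega,e_i\wedge\eta\rangle$.

For $i\le m<j$, the operator $c_{ij}=e_i\wedge\iota_j$ lowers $\mathcal N$ by one, and $\sum c_{ij}^*c_{ij}=\mathcal N^2$. Hence, for any constants $\eta_1,\eta_2$,
$$\sum_{i\le m<j}\langle c_{ij}\eta_1,\eta_2\rangle^2\le\nu(\eta_1)\,\langle(\mathcal N+1)\eta_2,\eta_2\rangle .$$
The choice $(\eta_1,\eta_2)=(\omega,\eta)$ bounds one mixed block by $\nu(1+\nu(\eta))$. For the other, take $(\eta_1,\eta_2)=(\eta,\omega)$. By hypothesis $c_{ij}\eta\perp\omega_*$, so the $\omega_*$-component of $\omega$ may be discarded. This gives the bound $2\nu\,\nu(\eta)$. ∎

### 4.2. Expansion of the energy

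For $s\in\{p,q\}$ define
$$\chi_s(t)=\frac{\frac2s(t^{s/2}-1)-(t-1)}{s-2},\qquad \Psi_s(U)=\tfrac12\big(\chi_s(a^2)+\chi_s(b^2)\big).$$
Then $\chi_s(1)=\chi_s'(1)=0$ and $\chi_s''(t)=\frac12t^{s/2-2}$. Every pair satisfies
$$1+\tfrac2s([U]_s^s-1)=\|U\|_2^2+(s-2)\int\Psi_s(U). \tag{4.3}$$
At $U=\omega$ we have $a^2=1+z$ and $b^2=1-z$. With $y=|z|+|Y|$, we have pointwise
$$\begin{aligned}\Psi_s(\omega+Y)={}&\frac{z^2}4+\frac{z^4}{24}+\Big\langle z\Gamma\omega-\frac{z^2}2\omega,Y\Big\rangle+\langle\omega,Y\rangle^2+\langle\Gamma\omega,Y\rangle^2\\&+O\big(\kappa z^4+z^6+(|z|^3+\kappa z^2)|Y|+L(y)|Y|^2\big).\end{aligned}\tag{4.4}$$
For $y\le1/4$ this is Taylor's formula. If $|Y|\ge1/8$, every term is $O(L(y)|Y|^2)$. In the remaining case $|z|\ge1/8$, and every term is $O(z^6)$.

Put $\lambda=S-m$, $\lambda_*=-\frac1{2N}-\frac1{6N^2}$ and $\varphi_*=-H/12$. By (4.2),
$$3\|\varphi_*\|_2^2+\tfrac12\int H\varphi_*=-\frac1{6N^2}+o(N^{-2}). \tag{4.5}$$

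**Lemma 4.2.** $\lambda\le\lambda_*+o(N^{-2})$.

*Proof.* Let $R=P_1(\varphi_*\omega_*)$, and let $\zeta$ be the projection of $z_*\Gamma\omega_*/(2N)$ onto $E^-$. Both are polynomials of degree at most four. We have $\|K(\varphi_*\omega_*)\|_2\le\|\nabla\varphi_*\|_2$ and $|(D+m)(z_*\Gamma\omega_*)|\le2$. Hence, in $L^2$,
$$R=\varphi_*\omega_*+O(N^{-3/2}),\qquad \zeta=\frac{z_*\Gamma\omega_*}{2N}+O(N^{-2}).$$

The pair $F=\omega_*+R+\zeta$ lies in $\mathcal X$. Since $DR=(m+4)R$ and $mD^{-1}\ge-1$,
$$m(F,D^{-1}F)\ge\|F\|_2^2-\tfrac1m\big(4\|R\|_2^2+N\|\zeta\|_2^2\big).$$
By (4.4) and Lemma 4.1,
$$\int\Psi_p(F)=\frac1{2(N+2)}+\frac1{2N^2}+\frac1{N^2}-\frac12\int H\varphi_*+\|\varphi_*\|_2^2+o(N^{-2}).$$
By (4.3), $[F]_p^2=\|F\|_2^2-\frac1m\int\Psi_p(F)+O(N^{-4})$. So (2.6) gives
$$\lambda\le4\|R\|_2^2+N\|\zeta\|_2^2-\int\Psi_p(F)+o(N^{-2}).$$
Insert $N\|\zeta\|_2^2=\frac1{2N^2}+o(N^{-2})$ and (4.5). ∎

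**Proposition 4.3.** *We have $\lambda=\lambda_*+o(N^{-2})$. For a ground state $U$, with $\omega$ as in Proposition 3.3 and $Y=U-\omega$,*
$$\nu=o(1),\qquad \|Y-\varphi_*\omega\|_2=o(1/N),$$
$$\int L(y)|Y|^2=o(N^{-2}),\qquad (KU,U)\ge-\frac{1+o(1)}{2N^2}.$$

*Proof.* Write $Y=\sigma\omega+R+\zeta$ with $R=P_1U$ and $\zeta=P_-U$. Put
$$\delta=\|R\|_*+\frac{\sqrt{1+\nu}}N,\qquad \varphi=\langle\omega,R\rangle,\qquad \Theta=\tfrac12z\Gamma\omega .$$
Then $1/N\le\delta=o(1)$. Since $S=(DU,U)$ and $[U]_q=1$, identity (4.3) gives
$$\lambda=\|R\|_*^2+(K\zeta,\zeta)-(1+\kappa)\int\Psi_q(U). \tag{4.6}$$
We evaluate the right side up to $o(\delta^2)$.

*Step 1: the remainder.* By Proposition 3.3, $\|\zeta\|_2\le\|KU\|_2/m=o(1/N)$. By (4.3), $\|U\|_2^2=1+o(1/N)$. Hence $\sigma=o(\delta)$ and $\|Y\|_2\le C\delta$.

By (3.8), $KU=\Theta+\mathcal E$ with $|\mathcal E|\le C(\kappa+z^2+|Y|+|Y|^2)$. Since $\|Y\|_4^4\le\|Y\|_2^{3/2}\|Y\|_{10}^{5/2}$, it follows that
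$$\|\mathcal E\|_2^2\le C\delta^{3/2},\qquad \|\zeta\|_2^2\le CN^{-2}(N^{-1}+\delta^{3/2})\le C\delta^2/N .$$

In $\int L(y)|Y|^2$, the set $\{y>\sqrt N\}$ contributes at most $N^{-3}\int y^9$. On its complement, use $L(y)\le\sqrt N$ for $\zeta$ and Lemma 2.1 for $\sigma\omega+R$. This gives $\int L(y)|Y|^2=o(\delta^2)$. The other error terms in (4.4) also have integral $o(\delta^2)$.

*Step 2: the nonpositive frequencies.* Since $K\zeta=P_-(\Theta+\mathcal E)$,
$$(K\zeta,\zeta)-2(\Theta,\zeta)=(K^{-1}P_-\mathcal E,\mathcal E)-(K^{-1}P_-\Theta,\Theta).$$
The first term on the right is $O(\delta^{3/2}/N)=o(\delta^2)$. From $|(K+N)\Theta|\le1$ we get
$$-(K^{-1}P_-\Theta,\Theta)=\frac1{4N}\int z^2+O(N^{-5/2}). \tag{4.7}$$

*Step 3: the positive frequencies.* By (4.1), $\|z-z_*\|_2\le C\delta$. Hence $z$ may be replaced by $z_*$ in $\int z^4$ and in $\int z^2\langle\omega,Y\rangle$, at a cost $o(\delta^2)$. Lemma 4.1(i), applied to $z-z_*$, and Lemma 4.1(ii) give $(z\Gamma\omega,R)=o(\delta^2)$. Lemma 4.1(iii) gives $\int\langle\Gamma\omega,Y\rangle^2=o(\delta^2)$. So (4.6) becomes
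$$\lambda=-\Big(\frac{1+\kappa}4-\frac1{4N}\Big)\int z^2-\frac1{24}\int z_*^4+\|R\|_*^2-\|\varphi\|_2^2+\frac12\int H\varphi+o(\delta^2).$$
By (4.1) and (4.2), the first two terms sum to at least $-\frac1{2N}+\frac{\nu}{N^2}-o(N^{-2})$.

The degree one part of $\varphi$ is $o(\delta)$. Indeed, $r^{1-\kappa/2}=1+(1-\frac\kappa2)\langle\omega,Y\rangle+O(|Y|^2)$ is orthogonal to every linear function $l$. If $\|l\|_2=1$, this gives
$$|(l,\varphi)|\le\|\zeta\|_2+C\|l\|_4\|Y\|_4\|Y\|_2=o(\delta).$$
Put $R'=R-\varphi_*\omega$. Then $\|\langle\omega,R'\rangle\|_2^2\le\frac12\|R'\|_*^2+o(\delta^2)$. Completing the square and using (4.5), we obtain
$$\lambda\ge\lambda_*+\frac\nu{N^2}+\frac12\|R'\|_*^2-o(\delta^2).$$

Now $\delta^2\le C\|R'\|_*^2+C(1+\nu)N^{-2}$. Comparison with Lemma 4.2 gives $\nu=o(1)$, $\|R'\|_*=o(1/N)$, $\delta=O(1/N)$ and $\lambda=\lambda_*+o(N^{-2})$. The assertions about $Y$ follow from Step 1. Finally, (4.7) and the bound on $\mathcal E$ give
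$$(KU,U)\ge(K\zeta,\zeta)=-\frac{1+o(1)}{2N^2}.\qquad∎$$

## 5. The second variation

The derivative of the map $U\mapsto F$ is the bounded nonnegative matrix field
$$\mathcal A=\mathrm{diag}\big(a^\kappa(1+\kappa\,\hat\alpha\otimes\hat\alpha),\ b^\kappa(1+\kappa\,\hat\beta\otimes\hat\beta)\big).$$
Write $S\mathcal A=m+V+B$, where $V$ is given by (3.8) and $B\ge0$ is the part of rank two. Put
$$\mathcal Q(\xi)=(D\xi,\xi)-S(\mathcal A\xi,\xi)=(K\xi,\xi)-((V+B)\xi,\xi),\qquad\xi\in H^1 .$$
With $V_+$ the positive part of $V$, we have pointwise
$$\langle(V_++B)\xi,\xi\rangle\le\langle\omega,\xi\rangle^2+\langle\Gamma\omega,\xi\rangle^2+C(\kappa+L(y))|\xi|^2 .$$
Suppose that $\xi\in E^+$ and $\int x\langle\omega,\xi\rangle=0$. Lemmas 2.1 and 4.1(iii) then give
$$((V_++B)\xi,\xi)\le(1+o(1))|P_0\xi|^2+\big(\tfrac12+o(1)\big)\|\xi\|_*^2. \tag{5.1}$$
This uses no information on $U$ except that $\|U-\omega\|_t=o(1)$ for every $t$. Constant directions need a finer estimate.

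**Proposition 5.1.** *The form $\mathcal Q$ is positive definite on the space of all $\xi\in E^+\cap H^1$ with*
$$P_0\xi\perp\omega,\qquad P_0\xi\perp\ker(\mathcal N-1),\qquad \int x\langle\omega,\xi\rangle=0 .$$
*This space has codimension at most $1+m^2+N$ in $E^+\cap H^1$.*

*Proof.* The count follows from $\dim\ker(\mathcal N-1)=m^2$. Write $\xi=t\eta+\xi'$, where $\xi'=P_1\xi$ and $\eta$ is a unit constant satisfying the first two conditions. Since $\omega=\pm\omega_*+o(1)$, we have $\nu(\eta)\ge2-o(1)$.

*Step 1: truncation of the potential.* By Proposition 4.3, the set $\Omega=\{y>1/4\}$ has measure $o(N^{-2})$. Replace the two entries of $V$ by their maxima with $-1$, and call the result $V'=\ell+h\Gamma$, with scalar $\ell$ and $h$. Then $V\le V'\le V_+$ and $|(V'-V)U|\le C\mathbf 1_\Omega$. It suffices to prove the claim with $V'$ in place of $V$.

Taylor's formula outside $\Omega$ gives
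$$V'=\lambda+\tfrac12z\Gamma-\tfrac14z^2+\varphi_*+O\big(\kappa y+|z|^3+|Y-\varphi_*\omega|+\min(y,1)|Y|\big).$$
This also holds on $\Omega$, where $|V'|\le C(1+|Y|)$. By Proposition 4.3 and (4.1), we have in $L^2$
$$\ell=\mathrm{const}-\tfrac13H+o(1/N),\qquad h=\tfrac12z_*+o(1/N). \tag{5.2}$$

*Step 2: the constant direction.* We have
$$(V'\omega,\omega)=(V'U,\omega-Y)+(V'Y,Y),\qquad (VU,\omega-Y)=-(KU,U).$$
Also $|V'|\le C(\kappa+L(y))$. So Proposition 4.3 gives $(V'\omega,\omega)\le(\frac12+o(1))N^{-2}$. The function $\ell$ contributes equally for $\eta$ and $\omega$, because both have length one at every point. By (4.1) and (5.2),
$$(V'\eta,\eta)=(V'\omega,\omega)+\int h\,(z_\eta-z)\le\frac{\frac12-(4-o(1))\nu(\eta)}{N^2}.$$
Next, $U=(1+\varphi_*)\omega+o(1/N)$ in $L^2$. Hence Lemma 4.1(iv) gives
$$(B\eta,\eta)\le C\int\big(\langle U,\eta\rangle^2+\langle\Gamma U,\eta\rangle^2\big)+C\int_\Omega(1+|Y|)=o(1)\frac{\nu(\eta)}{N^2}.$$

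*Step 3: the mixed terms.* For $V'$, use (5.2), (4.2) and Lemma 4.1(ii). For $B$, use the Cauchy–Schwarz inequality and (5.1). Together they give
$$|((V'+B)\eta,\xi')|\le\frac1N\Big(\frac{\sqrt8}3+o(1)\sqrt{\nu(\eta)}\Big)\|\xi'\|_* .$$
Combining this with Step 2, estimate (5.1) for $\xi'$, and Young's inequality, we find
$$\mathcal Q(\xi)\ge\big(\tfrac14-o(1)\big)\|\xi'\|_*^2+\frac{t^2}{N^2}\Big((4-o(1))\nu(\eta)-\frac12-\frac{32}9\Big).$$
The last bracket exceeds $3$ for large $n$. ∎

For $G\in\mathcal X$ put
$$\mathcal Q^*(G)=(\mathcal A^{-1}G,G)-S(G,D^{-1}G).$$
The first term is $+\infty$ unless each component of $G$ vanishes where the corresponding block of $\mathcal A$ does. If it is finite, then $G\in L^2$.

Let $\mathcal T=\{\mathcal L_XF:X\in\mathfrak{so}(N,1)\}$, where $\mathcal L_X$ denotes the infinitesimal conformal action.

**Corollary 5.2.** *We have $\dim\mathcal T\le m^2+N$. If equality holds, then every $G\in\mathcal X$ with $(U,G)=0$ and $\mathcal Q^*(G)\le0$ belongs to $\mathcal T$.*

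*Proof.* Let $G\ne0$ and $\mathcal Q^*(G)\le0$. Put $\xi=(P_0+P_1)D^{-1}G$. Then
$$(D\xi,\xi)=(G,\xi)\ge(G,D^{-1}G)\ge S^{-1}(\mathcal A^{-1}G,G)>0 .$$
Hence $\xi\ne0$, and
$$S(\mathcal A\xi,\xi)\ge2(G,\xi)-S^{-1}(\mathcal A^{-1}G,G)\ge(D\xi,\xi).$$
That is, $\mathcal Q(\xi)\le0$. By Proposition 5.1, every subspace on which $\mathcal Q^*\le0$ has dimension at most $1+m^2+N$.

By Lemma 3.1 we may differentiate (2.7) along the conformal group. This gives $\mathcal L_XF=\mathcal A\mathcal L_XU$ and $D\mathcal L_XU=S\mathcal L_XF$. So $\mathcal T$ lies in the kernel of the bilinear form $\mathcal Q^*$. Also $\mathcal AU=(1+\kappa)F$, which gives $\mathcal Q^*(F,G)=-(U,G)/m$. In particular $\mathcal Q^*(F)<0$, and $\mathcal T$ is orthogonal to $U$.

Thus $\mathcal Q^*\le0$ on $\mathbb RF\oplus\mathcal T$, which proves the bound. If $G$ is as in the second assertion, then $\mathcal Q^*\le0$ on $\mathbb RF+\mathcal T+\mathbb RG$. By the dimension bound, $G\in\mathbb RF\oplus\mathcal T$. Since $(U,G)=0$, it follows that $G\in\mathcal T$. ∎

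## 6. Proof of Theorem 1.1

### 6.1. The sharp constant and the extremals

*Proof of (a) and (b).* *Step 1: symmetry.* Let $\mathfrak s=\{X:\mathcal L_XF=0\}$. Since $\dim\mathfrak{so}(N,1)=N+m^2+2\binom m2$, Corollary 5.2 gives $\dim\mathfrak s\ge2\binom m2$.

Write $X\in\mathfrak s$ as $X_0+\nabla l$, with $X_0\in\mathfrak{so}(N)$ and $l=v\cdot x$. Its flow preserves $U$. So $f=r^{1-\kappa/2}$ satisfies $Xf+\frac{n-2}{2n}f\operatorname{div}X=0$. Multiply by $l$, integrate, and use $\int xf=0$. The result is
$$0=\int f\Big(|v|^2-\frac{n+4}2l^2\Big)=\big(\tfrac12+o(1)\big)|v|^2 .$$
Hence $X$ is an infinitesimal rotation. It fixes $\omega$ and therefore commutes with $\gamma_\omega$. Since $\nu=o(1)$, we have $\gamma_m>\gamma_{m+1}$, so $X$ preserves the span of $e_1,\dots,e_m$. Comparing dimensions gives
$$\mathfrak s=\mathfrak{so}(m)\oplus\mathfrak{so}(m),\qquad \dim\mathcal T=m^2+N. \tag{6.1}$$

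*Step 2: the ground state is toroidal.* Write $x=(\theta_1\cos s,\theta_2\sin s)$ with $\theta_i\in\mathbb S^k$ and $0<s<\pi/2$. By (6.1), $\alpha=\alpha_1+\alpha_2$, where $\alpha_i=\psi_i(s)\,\mathrm{vol}_{\mathbb S^k}(\theta_i)$.

Each $\alpha_i$ is the odd part of $\alpha$ under a reflection, so $d\alpha_i\in L^p$. Each is gauge-minimal. The forms $\alpha_1,\alpha_2$ are pointwise orthogonal, and so are their differentials. Minkowski's inequalities in $L^{p/2}$ and $L^{q/2}$ give
$$S^2\|\alpha\|_q^2=\|d\alpha\|_p^2\ge\sum_i\|d\alpha_i\|_p^2\ge S^2\sum_i\|\alpha_i\|_q^2\ge S^2\|\alpha\|_q^2 .$$

Suppose that both summands are nonzero. Equality forces $|\alpha_2|=c|\alpha_1|$ and $|d\alpha_2|=c|d\alpha_1|$ with the same $c>0$. That is, $|\psi_2|=c|\psi_1|\tan^ks$ and $|\psi_2'|=c|\psi_1'|\tan^ks$. Where $\psi_1\ne0$, it follows that
$$\Big|\frac{\psi_1'}{\psi_1}+\frac k{\sin s\cos s}\Big|=\Big|\frac{\psi_1'}{\psi_1}\Big| .$$
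So $\psi_1$ is a nonzero multiple of $\tan^{-k/2}s$ on all of $(0,\pi/2)$. This contradicts the boundedness of $U$.

After a rotation we thus have $\alpha=\alpha_1$. Then $U$ is invariant under $SO(m)\times O(m)$, so $\omega=\pm\omega_*$. Changing the sign if necessary, we may assume $\omega=\omega_*$. Note also that $D'U=0$.

*Step 3: uniqueness.* Let $U$ and $U'$ be two ground states in this position with respect to the same basis, and put $\xi=U-U'$. Let $\bar{\mathcal A}\ge0$, $\bar{\mathcal Q}$ and $\bar F$ be the averages of $\mathcal A$, $\mathcal Q$ and $F$ along the segment from $U'$ to $U$. Then $D\xi=S\bar{\mathcal A}\xi$, so $\xi$ lies in the kernel of $\bar{\mathcal Q}$. Writing $\xi=\xi^++\xi^-$ with $\xi^\pm\in E^\pm$, we get
$$\bar{\mathcal Q}(\xi^+)=\bar{\mathcal Q}(\xi^-)\le-m\|\xi^-\|_2^2 .$$

By symmetry, $P_0\xi=t\omega_*$ and $\int x\langle\omega_*,\xi^+\rangle=0$. Estimate (5.1) holds along the segment, so $\bar{\mathcal Q}(\xi^+)\ge\frac14\|\xi^+\|_*^2-2t^2$. Hence $\|\xi\|_2\le C|t|$.

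On the other hand, $[U]_q=[U']_q$ gives $(\bar F,\xi)=0$, and $\|\bar F-\omega_*\|_2=o(1)$. Thus $|t|\le o(1)\|\xi\|_2$, and $\xi=0$.

*Step 4: the hyperbolic profile.* A ground state exists by Lemma 2.2. Under stereographic projection its first component becomes $A(\psi)$, where $\psi$ is radial and the hyperbolic radius $t$ satisfies $\cosh t=1/\cos s$. Since $|\psi|\le C\cos^ks$, truncation shows that $\psi\in\mathcal D^{1,p}(\mathbb H^m)$. So equality holds in (1.2), and $\psi$ minimizes $\Lambda_m$.

Because $p<q$, a minimizer has one sign. The radial equation for $\psi_*=|\psi|$ is
$$-\sinh^kt\;|\psi_*'|^{p-2}\psi_*'=c\int_0^t\psi_*^{q-1}\sinh^k\tau\,d\tau,\qquad c>0 .$$
It shows that $\psi_*$ is strictly decreasing and positive. Together with Step 3, this proves (b). The expansion in (a) is Proposition 4.3. ∎

### 6.2. Stability and the inverse iteration

We follow the compactness scheme of Bianchi and Egnell [BE]. As in Figalli and Zhang [FZ], perturbations are measured by a convexity remainder, because $p<2$.

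*Proof of (c) and (d).* Fix $n\ge n_0$. For $\tilde F\in\mathcal X$ put
$$\mathcal D(\tilde F)=1+\tfrac2p([\tilde F]_p^p-1)-S(\tilde F,D^{-1}\tilde F).$$
If $\tilde F$ is associated with $\alpha$, then $\mathcal D(\tilde F)=1-S/Q(\alpha)$.

*Step 1: a limiting perturbation.* Let $Q(\alpha_j)\to S$ with $Q(\alpha_j)>S$, and let $F_j$ be the associated pairs. We pass to subsequences freely. By Lemma 2.2 we may assume that $F_j\to F$, where $F$ corresponds to a normalized ground state $U$.

Choose a linear map $\pi:\mathcal X\to\mathbb R^{\dim\mathcal T}$, given by integration against smooth pairs, that is bijective on $\mathcal T$. By the implicit function theorem, further conformal maps close to the identity ensure that $G_j=F_j-F$ satisfies $\pi(G_j)=0$.

By (2.7),
$$\mathcal D(F+G)=\mathcal B(G)-S(G,D^{-1}G),\qquad \mathcal B(G)=\tfrac2p([F+G]_p^p-1)-2(U,G).$$
Put $t_j^2=\mathcal B(G_j)=-2(U,G_j)$, which tends to zero. Since $F$ is bounded, $\mathcal B(G)\ge c\int\min(|G|^2,|G|^p)$. Hence $G_j/t_j$ is the sum of a sequence bounded in $L^2$ and a sequence tending to zero in $L^p$.

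Let $G$ be its weak limit. Then $\pi(G)=0$ and $(U,G)=0$. Since $D^{-1}$ is compact on $L^2$,
$$t_j^{-2}\mathcal D(F_j)\to1-\tau,\qquad \tau:=S(G,D^{-1}G).$$
For bounded $\xi$, Young's inequality applied to $F+G_j$ and $U+t_j\xi$ gives
$$\mathcal B(G_j)\ge2t_j(G_j,\xi)-t_j^2(\mathcal A\xi,\xi)-o(t_j^2).$$
Dividing by $t_j^2$ and optimizing over $\xi$ in the limit yields $(\mathcal A^{-1}G,G)\le1$.

If $\tau\ge1$, then $G\ne0$ and $\mathcal Q^*(G)\le0$. By (6.1) and Corollary 5.2, $G\in\mathcal T$, which contradicts $\pi(G)=0$. Therefore $\tau<1$.

*Step 2: stability.* If (c) failed, there would be a sequence as in Step 1 with $\mathcal D(F_j)=o(\|G_j\|_p^2)$. But $\|G_j\|_p\le Ct_j$ and $\tau<1$, a contradiction.

*Step 3: the rate.* Let $\tilde F$ be associated with a gauge-minimal $\alpha$. Then $*\tilde F_1$ is a multiple of $dI(\alpha)$. Maximizing $(\tilde F,D^{-1}\tilde F)$ over the second component, at fixed norm, therefore gives $1/Q(I(\alpha))$. In particular $Q(I(\alpha))\le Q(\alpha)$. The minima of $\mathcal D$ over the first component alone and over the second component alone are, respectively,
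$$\frac{1-(S/Q(\alpha))^q}q\qquad\text{and}\qquad\frac{1-(S/Q(I(\alpha)))^q}q .$$

Suppose that (d) fails. Then there is a sequence as in Step 1 for which both minima equal $(1+o(1))\mathcal D(F_j)$. Replace one component of $G_j$ by the same component of $\tau t_jG$. Do this for each component and add the two resulting inequalities.

The integrand of $\mathcal B(G)$ is at most $C\langle\mathcal A^{-1}G,G\rangle$. By dominated convergence, $t_j^{-2}\mathcal B(\tau t_jG)\to\tau^2(\mathcal A^{-1}G,G)\le\tau^2$. After division by $t_j^2$, the limit is
$$2(1-\tau)\le1+\tau^2-2\tau^2 .$$
This says $(1-\tau)^2\le0$, contrary to $\tau<1$. ∎

## 7. Numerical values and open problems

The following comparison is not used in any proof. For $n=3$, the three terms in the bracket of Theorem 1.1(a) sum to about $1.8646$. In the same normalization, the toroidal value $11.26147$ computed in [Me] corresponds to about $1.8590$.

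**Question 7.1.** Does Theorem 1.1 hold for every odd $n\ge3$? Our estimates are asymptotic and give no usable value of $n_0$.

**Question 7.2.** Are the extremals of the conformally invariant inequality toroidal in degrees far from $n/2$? This includes the case of $1$-forms considered by Frank and Loss. There the exponents are not close to $2$, so the comparison with the scalar inequality in Section 3 would have to be replaced.

## References

[Be1] W. Beckner, *Sobolev inequalities, the Poisson semigroup, and analysis on the sphere $S^n$*, Proc. Natl. Acad. Sci. USA 89 (1992).

[Be2] W. Beckner, *Sharp Sobolev inequalities on the sphere and the Moser–Trudinger inequality*, Ann. of Math. 138 (1993).

[BE] G. Bianchi, H. Egnell, *A note on the Sobolev inequality*, J. Funct. Anal. 100 (1991).

[BM] B. Bieganowski, J. Mederski, *Explicit counterexamples to Frank–Loss optimizer conjectures for critical Dirac and vector Sobolev inequalities*, arXiv:2610.15787.

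[CGH] D. Calderbank, P. Gauduchon, M. Herzlich, *Refined Kato inequalities and conformal weights in Riemannian geometry*, J. Funct. Anal. 173 (2000).

[Co] A. J. Coleman, *Structure of fermion density matrices*, Rev. Mod. Phys. 35 (1963).

[DEFFL] J. Dolbeault, M. J. Esteban, A. Figalli, R. L. Frank, M. Loss, *Sharp stability for Sobolev and log-Sobolev inequalities, with optimal dimensional dependence*, Camb. J. Math. (2025), arXiv:2209.08651.

[FZ] A. Figalli, Y. R.-Y. Zhang, *Sharp gradient stability for the Sobolev inequality*, Duke Math. J. 171 (2022).

[FL1] R. L. Frank, M. Loss, *Which magnetic fields support a zero mode?*, J. Reine Angew. Math. 788 (2022).

[FL2] R. L. Frank, M. Loss, *Existence of optimizers in a Sobolev inequality for vector fields*, Ars Inven. Anal. (2022).

[He] J. Hersch, *Quatre propriétés isopérimétriques de membranes sphériques homogènes*, C. R. Acad. Sci. Paris 270 (1970).

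[Hi] O. Hijazi, *A conformal lower bound for the smallest eigenvalue of the Dirac operator and Killing spinors*, Comm. Math. Phys. 104 (1986).

[Lie] E. H. Lieb, *Sharp constants in the Hardy–Littlewood–Sobolev and related inequalities*, Ann. of Math. 118 (1983).

[Lio] P.-L. Lions, *The concentration-compactness principle in the calculus of variations. The limit case, Part 1*, Rev. Mat. Iberoam. 1 (1985).

[Me] J. Mederski, *Critical curl extremals and the hyperbolic plane*, arXiv:2610.41804.

[MS] J. Mederski, A. Szulkin, *A Sobolev-type inequality for the curl operator and ground states for the curl–curl equation with critical Sobolev exponent*, Arch. Ration. Mech. Anal. 241 (2021).

[Sc] C. Scott, *$L^p$ theory of differential forms on manifolds*, Trans. Amer. Math. Soc. 347 (1995).

[Sem] U. Semmelmann, *Conformal Killing forms on Riemannian manifolds*, Math. Z. 245 (2003).

[Seo] J. Seo, *Sharp Dirac–Sobolev inequalities in low dimensions*, arXiv:2611.37607.

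[WZ1] G. Wang, M. Zhang, *On the sharp constants in curl-Sobolev inequalities on $\mathbb S^n$*, arXiv:2607.19091.

[WZ2] G. Wang, M. Zhang, *The sharp curl-Sobolev inequality*, arXiv:2607.23827.
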